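\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Area}{Area}
\numberwithin{equation}{section}

\begin{document}
\title{Minimal surfaces in $\HH^2\times\R$ with finite limit set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a properly immersed minimal surface in $\HH^2\times\R$, of any topological type, has quadratic area growth if and only if it accumulates at finitely many points of the ideal circle of $\HH^2$. Its density at infinity is then an integer. We deduce a counterpart of Collin's theorem: a complete minimal surface has finite total curvature if and only if it is proper, has finite genus and has finitely many such limit points. Both theorems hold in $M\times\R$ for every Hadamard manifold $M$ of pinched negative curvature.
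\end{abstract}

\maketitle

\section{Introduction}

Among the complete minimal surfaces of $\HH^2\times\R$, those of finite total curvature are the best understood. Hauswirth and Rosenberg \cite{hr} showed that such a surface is conformally a punctured compact Riemann surface and that its total curvature is a multiple of $2\pi$. Hauswirth, Nelli, Sa Earp and Toubiana \cite{hnst} showed that it is proper and described its ends. The examples include the Scherk graphs over ideal polygons \cite{cr}, the horizontal catenoids and $k$-noids of Pyo \cite{p} and of Morabito and Rodr\'iguez \cite{mr}, and surfaces of positive genus \cite{mmr} (see \cite{cir} for a recent account).

It is less clear how to recognize that the total curvature of a given surface is finite. In $\R^3$ the topology decides: by Collin's theorem \cite{c}, a properly embedded minimal surface with finite topology and more than one end has finite total curvature. Collin, Hauswirth and Rosenberg \cite{chr} proved a theorem of this kind in finite volume quotients of $\HH^2\times\R$. In $\HH^2\times\R$ itself the rotational catenoid is a counterexample. So a condition at infinity is needed, and the question is how weak it can be. Sa Earp and Toubiana \cite{st2} treated stable ends asymptotic to a vertical plane. The strongest result we know is that of Hauswirth, Menezes and Rodr\'iguez \cite{hmr}: a proper minimal surface of finite topology has finite total curvature if each end is asymptotic to an admissible polygon at infinity. This hypothesis prescribes the whole asymptotic boundary, including the geodesics in $\HH^2\times\{\pm\infty\}$ and the way in which the sheets of the surface approach them.

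In this paper we show that it is enough to count points of the circle $\partial_\infty\HH^2$. Let the \emph{limit set} $\Lambda(\Sigma)$ be the set of $\xi\in\partial_\infty\HH^2$ such that $\Sigma$ accumulates at some point of the line $\{\xi\}\times\R$. We prove that \emph{a complete minimal surface has finite total curvature if and only if it is proper, its genus is finite and its limit set is finite} (Theorem \ref{t:ftc}). In particular every proper minimal surface of finite genus lying over an ideal polygon has finite total curvature. Nothing is assumed about embeddedness, stability, the number of ends or the behavior as the height tends to $\pm\infty$. The same holds for a single end.

This comes from a theorem with no topological hypothesis at all: \emph{a properly immersed minimal surface has quadratic area growth if and only if its limit set is finite} (Theorems \ref{t:area} and \ref{t:conv}). In that case each limit point carries an integer multiplicity. The multiplicities add up to an even number $2\Theta$, the area in a ball of radius $R$ is $\pi\Theta R^2+O(R)$, and the surface is parabolic with at most $\Theta$ ends. If the genus is finite and there is no boundary, the total curvature is $2\pi(\chi(\Sigma)-\Theta)$.

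The proofs use neither the sinh-Gordon equation nor comparison with model surfaces. They work when $\HH^2$ is replaced by a Hadamard manifold of pinched negative curvature and any dimension, and we write them in that setting. Near an isolated limit point the surface is squeezed exponentially onto a vertical half-plane. We show that the projection of its area to this half-plane is a doubling measure, and then that the logarithm of the mollified density has exponentially small gradient. So the density tends to a constant, uniformly in the height.

That a thin slab controls area was found in $\R^3$ by Collin, Kusner, Meeks and Rosenberg \cite{ckmr}. Recently Colding and Minicozzi \cite{cm} proved volume doubling in thin Euclidean slabs of any dimension, and Lemma \ref{l:double} is an analogue of these results. The integrality of the multiplicities follows the idea of Allard's strong constancy lemma \cite{a}.

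\section{Preliminaries}

Let $(M,g)$ be a complete simply connected Riemannian manifold of dimension at least two, with sectional curvature in $[-a^2,-1]$. For $M=\HH^2$ we have $a=1$. We fix $o\in M$ and write $\rho=\dist(o,\cdot)$. Let $t$ be the coordinate of $\R$, and let $B_R=\{\rho^2+t^2\le R^2\}\subset M\times\R$. A \emph{vertical plane} is the product of a complete geodesic of $M$ with $\R$.

Throughout, $\Sigma$ is a smooth immersed minimal surface in $M\times\R$ whose boundary is compact and possibly empty. Area is counted with multiplicity. The surface has \emph{quadratic area growth} if $\Area(\Sigma\cap B_R)\le CR^2$ for all $R\ge1$. Its \emph{limit set} $\Lambda(\Sigma)$ consists of the points $\xi\in\partial_\infty M$ for which there are $(x_i,t_i)\in\Sigma$ with $x_i\to\xi$ and $t_i$ bounded.

Functions on $M$ are also regarded as functions on $\Sigma$. The symbols $D$ and $\Hess$ refer to $M$, while $\nabla$ and $\Delta$ refer to $\Sigma$. Put $\nu=\sqrt{1-|\nabla t|^2}$. Since $\Sigma$ is minimal, $\Delta t=0$, and $\Delta y$ is the trace of $\Hess y$ over $T\Sigma$. The trace of $g$ is $1+\nu^2$. Hence
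\begin{equation}\label{e:trace}
\Hess y\ge yg\ \Rightarrow\ \Delta y\ge(1+\nu^2)y,\qquad
\Hess y\le yg\ \Rightarrow\ \Delta y\le(1+\nu^2)y .
\end{equation}

Let $f$ be a function on $M$ with $|Df|=1$, and let $G$ be the Gram matrix of $\nabla f,\nabla t$. These vectors are the projections to $T\Sigma$ of two orthonormal vectors, so $0\le G\le I$. The \emph{tilt} $\ep=\ep_f\ge0$ is defined by
\[
\ep^2=\operatorname{tr}(I-G)=2-|\nabla f|^2-|\nabla t|^2 .
\]
It is the trace of $g-df^2$ over $T\Sigma$, and it vanishes exactly where $T\Sigma$ is spanned by $Df$ and $\partial_t$. We have
\begin{equation}\label{e:gram}
\|I-G\|\le\ep^2,\qquad |G_{12}|\le\tfrac12\ep^2,\qquad |G_{12}|\le\nu|\nabla t| .
\end{equation}
For the last inequality, add $G_{12}^2\le G_{11}G_{22}$ and $G_{12}^2\le(1-G_{11})(1-G_{22})$ with weights $1-G_{22}$ and $G_{22}$.

For a unit speed geodesic $\gamma$ we use the Busemann function $b(x)=\lim_{s\to\infty}(s-\dist(x,\gamma(s)))$, which increases toward $\gamma(+\infty)$.

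\begin{thm}[Hessian comparison, see \cite{hi}]\label{t:hess}\
\begin{itemize}
\item[(1)] $\coth\rho\,(g-d\rho^2)\le\Hess\rho\le a\coth(a\rho)(g-d\rho^2)$.
\item[(2)] $b$ is of class $C^2$, $|Db|=1$, and $g-db^2\le-\Hess b\le a(g-db^2)$.
\item[(3)] Let $d$ be the distance to a closed convex set, and let $d(x)>0$. Near $x$ there is a smooth function $\tilde d\le d$ with $|D\tilde d|=1$ and $\tilde d(x)=d(x)$, such that $\Hess\sinh\tilde d\ge(\sinh\tilde d)\,g$ at $x$.
\end{itemize}
\end{thm}

To see (3), let $q$ be the point of the convex set nearest to $x$, and let $v\in T_qM$ point toward $x$. The hypersurface $S=\exp_q(v^\perp)$ separates $x$ from the convex set, and its second fundamental form vanishes at $q$. Moreover $q$ is the only point of $S$ nearest to $x$, and $x$ is not focal. So $\tilde d=\dist(\cdot,S)$ is smooth near $x$, and Riccati comparison gives $\Hess\tilde d\ge\tanh\tilde d\,(g-d\tilde d^2)$ at $x$.

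Taking traces in (1) and (2), we get
\begin{equation}\label{e:lap}
\ep_\rho^2\le\Delta\rho\le2a\ep_\rho^2\quad(\rho\ge1),\qquad \ep_b^2\le-\Delta b\le a\ep_b^2 .
\end{equation}

Triangles in $M$ are uniformly thin, so star-shaped sets are uniformly quasiconvex. The next statement is therefore a special case of Proposition 2.5.4 of \cite{b}.

\begin{thm}[Convex hulls, \cite{b}]\label{t:hull}
There is a constant $c_0=c_0(a)$ such that the closed convex hull of any closed star-shaped set $Q\subset M$ lies within distance $c_0$ of $Q$.
\end{thm}

\begin{thm}[Area and total curvature, Theorem 5.2.1 of \cite{sst}, see also \cite{l}]\label{t:sh}
Let $S$ be a complete, connected, noncompact surface of finite topology without boundary, with $K\le0$ outside a compact set. If $A(r)$ is the area of the intrinsic ball of radius $r$ about a fixed point, then
\[
\lim_{r\to\infty}\frac{2A(r)}{r^2}=2\pi\chi(S)-\int_SK\,dA\ \in[0,\infty].
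\]
\end{thm}

\begin{thm}[Schoen type theorem, \cite{hnst}]\label{t:schoen}
A complete connected minimal surface in $\HH^2\times\R$ with finite nonzero total curvature and two ends, each asymptotic to a vertical plane, is a horizontal catenoid.
\end{thm}

The following computation lets us cut off in the vertical direction without losing subharmonicity.

\begin{lem}\label{l:cut}
Let $0<\delta\le\frac18$, $\tau\in\R$ and $\beta=\cos\delta(t-\tau)$. Let $y$ be a $C^2$ function on an open subset of $M$. At any point of $\Sigma$ where $\beta>0$, $y>0$, $\Hess y\ge yg$ and $|Dy|^2\le\frac54y^2$, we have $\Delta(y\beta^3)\ge\frac1{16}y\beta^3$.
\end{lem}

\begin{proof}
We have $\Delta\beta^3=(6\beta\beta'^2-3\delta^2\beta^3)|\nabla t|^2$. By the last inequality of \eqref{e:gram},
\[
2|\langle\nabla y,\nabla\beta^3\rangle|\le6\beta^2|\beta'|\,|Dy|\,\nu|\nabla t|
\le6y\beta\beta'^2|\nabla t|^2+\tfrac{15}8\nu^2y\beta^3 .
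\]
With \eqref{e:trace} this gives $\Delta(y\beta^3)\ge(1-\frac78\nu^2-3\delta^2)y\beta^3\ge\frac1{16}y\beta^3$.
\end{proof}

\section{Minimal surfaces with finite limit set}

In this section $\Sigma$ is properly immersed and $\Lambda(\Sigma)=\{\xi_1,\dots,\xi_k\}$, $k\ge0$. Let $\gamma_j$ be the unit speed geodesic with $\gamma_j(0)=o$ and $\gamma_j(+\infty)=\xi_j$. Let $b_j$ be its Busemann function and $d_j=\dist(\cdot,\gamma_j)$. The constants $C$ may depend on $\Sigma$, but never on the height.

The limit set sees only bounded heights, but it confines the whole surface. In $\HH^2\times\R$ this can also be proved with the barriers of \cite{st1}.

\begin{lem}\label{l:conf}
There is a constant $c$ such that the projection of $\Sigma$ to $M$ lies within distance $c$ of $\{o\}\cup\bigcup_j\gamma_j([0,\infty))$.
\end{lem}

\begin{proof}
Let $B$ be a closed ball centered at $o$ which contains the projection of $\partial\Sigma$. Let $U$ be a closed neighborhood of $\Lambda(\Sigma)$ in $\partial_\infty M$, and let $Q$ be the union of $B$ and the rays from $o$ to $U$. Let $d$ be the distance to the closed convex hull of $Q$. For each $T$ the set $\Sigma\cap\{d>0,\ |t|\le T\}$ is relatively compact, because $\Sigma$ is proper and the interior of $U$ contains the limit set.

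So for $\delta\le\frac18$ the function $W=\sinh d\,\cos^3\delta t$ attains its maximum on $\Sigma\cap\{|t|\le\pi/2\delta\}$. Suppose that the maximum is at least $2$. It is then attained at an interior point where $\sinh d\ge2$. Take $\tilde d$ from Theorem \ref{t:hess}(3) and put $y=\sinh\tilde d$. Then $y\cos^3\delta t$ has a local maximum at this point, and there $|Dy|^2=1+y^2\le\frac54y^2$. This contradicts Lemma \ref{l:cut}.

Hence $W<2$. Letting $\delta\to0$ we get $d\le2$ on $\Sigma$. By Theorem \ref{t:hull}, the projection of $\Sigma$ lies within distance $c_0+2$ of $Q$. Now shrink $U$ to $\Lambda(\Sigma)$.
\end{proof}

For $i\ne j$ the function $b_j$ is bounded above on $\gamma_i([0,\infty))$. So we can fix $s_0$ so large that the sets
\[
E_j=\Sigma\cap\{b_j\ge s_0\}
\]
are pairwise disjoint, miss $\partial\Sigma$, and satisfy $d_j\le c$ and $|\rho-b_j|\le2c$. The rest of $\Sigma$ lies over a bounded subset of $M$.

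In the next three lemmas we fix $j$ and drop it from the notation. We write $\ep=\ep_b$. The map
\[
z=(z_1,z_2)=(b,t):E\to[s_0,\infty)\times\R
\]
is proper.

\begin{lem}\label{l:thin}
On $E$ we have $d\le Ce^{-b/a}$ and $\Delta d^2\ge\ep^2-4a^2d^2$.
\end{lem}

\begin{proof}
Theorem \ref{t:hess}(2) gives $\Hess e^{-b/a}\le e^{-b/a}g$. Also $\Delta e^b\le e^b$ and $\Delta\cosh t\le\cosh t$. Where $d>0$, the function $d$ is smooth and $\Hess\sinh d\ge(\sinh d)g$. For $\lambda>0$ put
\[
f=\sinh d-e^{(s_0-b)/a}\sinh c-\lambda(e^b+\cosh t).
\]
Then $f\le0$ on $\partial E$ and $f\to-\infty$ at infinity in $E$. By \eqref{e:trace}, $\Delta f\ge(1+\nu^2)f$ wherever $f>0$. Hence $f\le0$, and letting $\lambda\to0$ proves the first claim.

The function $d^2$ is smooth on $M$. Given $x\in M$, let $e\in T_xM$ be the parallel translate of $\gamma'$ along the perpendicular from $\gamma$ to $x$, which we parametrize on $[0,1]$. For $v\in T_xM$ the second variation formula gives
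\[
\tfrac12\Hess d^2(v,v)\ge\int_0^1|J'|^2\ge|v|^2-\langle v,e\rangle^2,
\]
where $J$ is a Jacobi field with $J(0)$ tangent to $\gamma$ and $J(1)=v$. Since $Db=\gamma'$ on $\gamma$ and $\|\Hess b\|\le a$, we have $|Db-e|\le ad$. Therefore
\[
|v|^2-db(v)^2\le|v-\langle v,e\rangle Db|^2\le\Hess d^2(v,v)+2a^2d^2|v|^2 .
\]
The trace over $T\Sigma$ is the second claim.
\end{proof}

Define two measures on the half-plane by
\[
\mu=z_*(dA),\qquad\sigma=z_*(\ep^2dA).
\]
Let $\DD_r(z_0)$ be the open Euclidean disk of radius $r$ about $z_0$, and let $\Delta_0$ be the Euclidean Laplacian. If $H$ is a function on the plane, then $\Delta(H\circ z)=\sum G_{il}\partial_i\partial_lH+\partial_1H\,\Delta b$. So \eqref{e:gram} and \eqref{e:lap} give
\begin{equation}\label{e:H}
|\Delta(H\circ z)-(\Delta_0H)\circ z|\le C_H\,\ep^2,
\end{equation}
where $C_H$ depends only on $a$ and on bounds for the first two derivatives of $H$.

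\begin{lem}\label{l:double}
There is $s_1>s_0+4$ such that, for every $z_0=(s,\tau)$ with $s\ge s_1$,
\[
\mu(\DD_2(z_0))\le C\mu(\DD_{1/2}(z_0)),\qquad
\sigma(\DD_1(z_0))\le Ce^{-2s/a}\mu(\DD_{1/2}(z_0)).
\]
\end{lem}

\begin{proof}
Let $r=|z-z_0|$. Fix a smooth radial function $H$ on the plane which equals $\frac1r-\frac13$ for $r\ge\frac12$ and is at least $1$ for $r\le\frac12$. Put $W=H+C_Hd^2$ on $E\cap\{r\le4\}$. By \eqref{e:H} and Lemma \ref{l:thin},
\[
\Delta W\ge\Delta_0H-4a^2C_Hd^2 .
\]
Choose $s_1$ so that $4a^2C_Hd^2\le\frac1{128}$ when $b\ge s_1-4$. Since $\Delta_0r^{-1}=r^{-3}$, we have $\Delta W\ge\frac1{128}$ for $\frac12\le r\le4$, and $\Delta W\ge-C$ for $r\le\frac12$. Moreover $W\ge\frac16$ for $r\le2$, and $W<0$ for $r=4$.

Let $\zeta$ be a smooth nondecreasing function which is $0$ on $(-\infty,0]$ and $1$ on $[\frac16,\infty)$. Then $\zeta(W)$ has compact support in $\{r<4\}$, and
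\[
0\ge-\int\zeta'(W)|\nabla W|^2=\int\zeta(W)\Delta W
\ge\tfrac1{128}\,\mu(\DD_2\setminus\DD_{1/2})-C\mu(\DD_{1/2}).
\]
This is the first estimate. For the second, take a cutoff function $\psi$ supported in $\DD_2$ and equal to $1$ on $\DD_1$. By \eqref{e:H} the Laplacian of $\psi\circ z$ is bounded. So Lemma \ref{l:thin} gives
\[
\sigma(\DD_1)\le\int\psi\,(\Delta d^2+4a^2d^2)=\int d^2(\Delta\psi+4a^2\psi)\le Ce^{-2s/a}\mu(\DD_2).\qedhere
\]
\end{proof}

Fix a smooth function $\varphi\ge0$ with compact support in $\DD_1(0)$, positive on $\overline{\DD}_{1/2}(0)$ and of integral one. Define
\[
h(z_0)=\int\varphi(\cdot-z_0)\,d\mu,\qquad N(z_0)=\#\,z^{-1}(z_0).
\]

\begin{lem}\label{l:mult}
There is an integer $\theta\ge1$ with the following properties.
\begin{itemize}
\item[(1)] $|h(s,\tau)-\theta|\le Ce^{-2s/a}$ for all $s\ge s_1$ and all $\tau\in\R$.
\item[(2)] As $s\to\infty$, the translates of $\mu$ by $(-s,0)$ converge weakly to $\theta$ times Lebesgue measure.
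\item[(3)] As $s\to\infty$, the functions $N(\cdot+(s,0))$ converge to $\theta$ in measure on $\DD_{1/4}(0)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\psi$ be smooth with compact support in the open half-plane. The divergence theorem for $\psi\nabla z_i$ reads
\begin{equation}\label{e:first}
\int_E\Big(\sum_lG_{il}\,\partial_l\psi+\psi\,\Delta z_i\Big)dA=0,\qquad i=1,2 .
\end{equation}
By \eqref{e:gram} and \eqref{e:lap} it follows that
\begin{equation}\label{e:grad}
\Big|\int\partial_i\psi\,d\mu\Big|\le C\|\psi\|_{C^1}\,\sigma(\operatorname{supp}\psi).
\end{equation}
Take $\psi=\varphi(\cdot-z_0)$ and use Lemma \ref{l:double}. Since $\mu(\DD_{1/2}(z_0))\le Ch(z_0)$, we obtain
\[
|\partial_sh|+|\partial_\tau h|\le Ce^{-2s/a}\,h\qquad\text{on }[s_1,\infty)\times\R .
\]
The function $h$ is not identically zero, because $\xi$ is a limit point. So $h>0$ everywhere, and the gradient of $\log h$ is at most $Ce^{-2s/a}$. Hence $\log h(s,\tau)$ has a finite limit as $s\to\infty$. This limit does not depend on $\tau$, and the convergence is exponential and uniform in $\tau$. This proves (1) with a real number $\theta>0$.

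It follows that the translates of $\mu$ have locally bounded mass and that those of $\sigma$ tend to zero. By \eqref{e:grad}, any weak limit of the translates of $\mu$ has zero distributional gradient. With (1) this proves (2).

For (3) we translate $(s,0)$ to the origin and work in $\DD_1$. The Jacobian of $z$ is $\mathcal J=\sqrt{\det G}$, and $1-\ep^2\le\mathcal J\le1$. By the area formula, $z_*(\mathcal J\,dA)$ has density $N$. So $N\to\theta$ weakly. Since $\|G-\mathcal JI\|\le\ep^2$, equation \eqref{e:first} says that
\[
\partial_iN=\sum_l\partial_lF_{il}+f_i ,
\]
where $F_{il}$ and $f_i$ are measures of mass at most $C\sigma(\DD_1)\to0$.

Let $\zeta$ be a cutoff function supported in $\DD_1$ and equal to $1$ on $\DD_{1/2}$. Put $u=\zeta(N-\theta)$ and $\Gamma=\frac1{2\pi}\log|\cdot|$. From $u=\sum\partial_i\Gamma*\partial_iu$ we get
\[
u=\sum_{i,l}\partial_i\partial_l\Gamma*(\zeta F_{il})+\sum_i\partial_i\Gamma*\tilde f_i+\sum_i\partial_i\Gamma*\big((N-\theta)\partial_i\zeta\big),
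\]
where $\tilde f_i=\zeta f_i-\sum_lF_{il}\partial_l\zeta$ also has mass tending to zero. Mollify this identity at a scale less than $\frac18$. The following estimates are uniform in that scale. The first sum tends to zero in measure, by the weak $(1,1)$ inequality of Calder\'on and Zygmund. The second tends to zero in $L^1(\DD_1)$. The third tends to zero uniformly on $\DD_{1/4}$, since $\partial_i\zeta$ vanishes on $\DD_{1/2}$ and $N\to\theta$ weakly. Letting the scale go to zero we obtain (3). As $N$ takes integer values, $\theta$ is an integer.
\end{proof}

We call this integer the \emph{multiplicity} $\theta_j$ of $\xi_j$, and we put $\Theta=\Theta(\Sigma)=\frac12(\theta_1+\dots+\theta_k)$. From now on $s_1$ is chosen to work for all $j$.

\begin{thm}\label{t:area}
Let $\Sigma$ be a properly immersed minimal surface in $M\times\R$ with compact boundary and finite limit set. Then:
\begin{itemize}
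\item[(1)] $\Theta$ is an integer, and $\Theta\ge1$ unless $\Sigma$ is compact;
\item[(2)] the area of $\Sigma$ in balls of radius one is uniformly bounded, and
\[
\Area(\Sigma\cap B_R)=\pi\Theta R^2+O(R);
\]
\item[(3)] $\Sigma$ has at most $\Theta$ ends, and they are all parabolic.
\end{itemize}
\end{thm}

\begin{proof}
Let $\Sigma_0$ be the part of $\Sigma$ where $b_j\le s_1+1$ for all $j$. We first claim that
\begin{equation}\label{e:core}
\Area(\Sigma_0\cap\{|t-\tau|\le1\})\le C\qquad\text{for all }\tau\in\R .
\end{equation}
For bounded $\tau$ this follows from properness. So assume that the slab $|t-\tau|\le4\pi$ misses $\partial\Sigma$. Let $W=\cosh\rho\,\cos^3\frac18(t-\tau)$ in this slab and $W=0$ outside. This is a $C^2$ function, and $\Delta W\ge W/16$ by Lemma \ref{l:cut}. Let $\zeta\ge0$ be equal to $1$ on $\Sigma_0$, and on each $E_j$ let it be a smooth function of $b_j$ which vanishes for $b_j\ge s_1+2$. Then
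\[
\frac1{16}\int\zeta W\le\int\zeta\Delta W=\int W\Delta\zeta
\le C\sum_j\mu_j\big([s_1+1,s_1+2]\times[\tau-4\pi,\tau+4\pi]\big).
\]
The right side is bounded independently of $\tau$ by Lemma \ref{l:mult}(1). This proves \eqref{e:core}. If $k=0$ the right side is zero. Then $\Sigma$ has no points at large heights, and it is compact.

The bound on unit balls follows from \eqref{e:core} and Lemma \ref{l:mult}(1). The area of $\Sigma_0\cap B_R$ is $O(R)$. Since $|\rho-b_j|\le2c$ on $E_j$, the area of $E_j\cap B_R$ differs by $O(R)$ from the integral of $h_j$ over $\DD_R(0)\cap\{s\ge s_1\}$. This integral is $\frac\pi2\theta_jR^2+O(R)$, which proves (2).

The proper map $(b_j,t)$ has a degree modulo $2$ over the half-plane $s>s_0$. By Lemma \ref{l:mult}(3) this degree is $\theta_j$ modulo $2$. Choose a regular value $\tau$ of $t$ whose level set misses $\partial\Sigma$, and $s>s_0$ such that $(s,\tau)$ is a regular value of every map $(b_j,t)$. The part of $\Sigma\cap\{t=\tau\}$ where all $b_j\le s$ is a compact one-dimensional manifold. It has $\sum_jN_j(s,\tau)$ boundary points. So $\sum\theta_j$ is even, and (1) holds.

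Remove from $\Sigma$ a compact subsurface containing $\partial\Sigma$. The closure of each unbounded component of the complement satisfies the hypotheses of the theorem, so it has $\Theta\ge1$. By (2) these numbers add up to $\Theta(\Sigma)$. This bounds the number of ends. Parabolicity follows from (2) by the logarithmic cutoff argument.
\end{proof}

The multiplicities of a surface without boundary satisfy a polygon inequality.

\begin{cor}\label{c:bal}
Suppose also that $\Sigma$ is connected, has no boundary and is not a vertical plane. Then $\theta_j\le\Theta-1$ for every $j$. In particular $\Theta\ge2$, there are at least three limit points, and there are exactly four if $\Theta=2$.
\end{cor}

\begin{proof}
Let $w=e^{-|t|}$, and let $\psi\ge0$ be a bump function on $\R$ of integral one. For large $s$ define $\zeta=\int_{b_i-s}^\infty\psi$ on each $E_i$, and $\zeta=1$ elsewhere. Integrate the divergence of $\zeta w\nabla b_j$. This is allowed by Theorem \ref{t:area}(2). With \eqref{e:gram} and \eqref{e:lap} we get
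\[
\frac12\int\zeta w\,\ep_{b_j}^2\le-\sum_i\int_{E_i}\psi(b_i-s)\,w\,\langle\nabla b_i,\nabla b_j\rangle .
\]
For $i\ne j$ we have $Db_i+Db_j\to0$ on $E_i$ as $b_i\to\infty$, because $E_i$ approaches the geodesic from $\xi_j$ to $\xi_i$. Let $s\to\infty$ and use Lemmas \ref{l:double} and \ref{l:mult}. This gives
\[
\frac12\int w\,\ep_{b_j}^2\le2\Big(\sum_{i\ne j}\theta_i-\theta_j\Big)=4(\Theta-\theta_j).
\]
If $\theta_j\ge\Theta$, then $T\Sigma$ is everywhere spanned by $Db_j$ and $\partial_t$, and $\Sigma$ is a vertical plane.
\end{proof}

\section{Minimal surfaces with quadratic area growth}

\begin{thm}\label{t:conv}
A properly immersed minimal surface in $M\times\R$ with compact boundary and quadratic area growth has finite limit set.
\end{thm}

\begin{proof}
Now $\ep=\ep_\rho$ and $z=(\rho,t)$. Let $w=e^{-|t|}$, and choose $\rho_0\ge1$ with $\partial\Sigma\subset\{\rho<\rho_0\}$. The growth hypothesis gives
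\begin{equation}\label{e:growth}
\int_{\rho\le3R}e^{-|t|/R}\,dA\le CR^2\qquad(R\ge1).
\end{equation}
It also justifies the integrations by parts below, in which the fields decay exponentially in $t$.

We first show that a horizontal slab has only linear area growth. Let $u=u(\rho)\ge0$ be Lipschitz with compact support in $[\rho_0,\infty)$. Integrate the divergence of $uw\nabla\rho$. Since $\Delta\rho\ge\ep^2$ and $|\langle\nabla w,\nabla\rho\rangle|\le\frac12w\ep^2$, we get
\begin{equation}\label{e:mono}
\int\big(u'|\nabla\rho|^2+\tfrac12u\,\ep^2\big)w\,dA\le0 .
\end{equation}
For $R\ge2\rho_0$ choose $u$ equal to $1$ on $[R,2R]$, supported in $[R/2,3R]$, with $|u'|\le2/R$. Then \eqref{e:growth} and \eqref{e:mono} give $\int uw\ep^2\le CR$.

Next let $V(t)=\operatorname{sgn}(t)(e^{-|t|/R}-e^{-|t|})$. Then $|V|\le e^{-|t|/R}$ and $V'=w-R^{-1}e^{-|t|/R}$. Integrating the divergence of $uV\nabla t$, we find
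\[
\int uw|\nabla t|^2\le\frac3R\int_{\rho\le3R}e^{-|t|/R}\le CR .
\]
As $|\nabla t|^2+\ep^2\ge1$, the two estimates give $\int_{R\le\rho\le2R}w\le CR$.

Now apply \eqref{e:mono} to the function $u$ which rises linearly from $0$ to $1$ on $[s,s+1]$, equals $1$ on $[s+1,R]$, and falls linearly to $0$ on $[R,2R]$. Let $R\to\infty$. For every $s\ge\rho_0$ we obtain
\[
\int_{s\le\rho\le s+1}w|\nabla\rho|^2+\frac12\int_{\rho\ge s+1}w\,\ep^2\le C .
\]
Since $|\nabla\rho|^2+\ep^2\ge1$, it follows that
\begin{equation}\label{e:shell}
\int_{\rho\ge\rho_0+1}w\,\ep^2<\infty,\qquad\sup_{s\ge\rho_0+1}\int_{s\le\rho\le s+1}w<\infty .
\end{equation}

Let $f$ be a smooth function on the unit sphere of $T_oM$, extended to $M\setminus\{o\}$ as a constant on rays. By Rauch's theorem, $|Df|\le C_fe^{-\rho}$ for $\rho\ge1$. With $\varphi$ as in Section 3, put
\[
h_f(z_0)=\int_\Sigma\varphi(z-z_0)f\,dA .
\]
The divergence theorem for $\varphi(z-z_0)f\nabla z_i$, together with \eqref{e:gram} and \eqref{e:lap}, gives
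\[
|\partial_sh_f|+|\partial_\tau h_f|\le C_f\int_{z^{-1}(\DD_1(s,\tau))}(\ep^2+e^{-s})\,dA
\]
for large $s$. By \eqref{e:shell}, the right side is integrable in $s$ and tends to zero as $s\to\infty$, locally uniformly in $\tau$. Therefore $h_f(s,\tau)$ has a finite limit $L(f)$ as $s\to\infty$, and this limit does not depend on $\tau$. The functional $L$ is linear and nonnegative.

Let $\xi\in\Lambda(\Sigma)$, and choose $(x_i,t_i)\in\Sigma$ with $x_i\to\xi$ and $t_i\to\tau$. Suppose that $f\ge0$ and that $f=1$ near the direction of $\xi$. For large $i$, we have $f=1$ on the ball of radius $\frac14$ about $(x_i,t_i)$, and $z$ maps this ball into $\DD_{1/2}(\rho(x_i),\tau)$. By the monotonicity formula, the ball contains a part of $\Sigma$ of area at least $\pi/16$. Hence
\[
L(f)\ge c_1:=\frac\pi{16}\min_{\overline{\DD}_{1/2}}\varphi>0 .
\]
For $k$ distinct limit points we can choose $k$ such functions with sum at most $1$. So $k\le L(1)/c_1$.
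\end{proof}

\section{Complete minimal surfaces of finite total curvature}

\begin{thm}\label{t:ftc}
Let $\Sigma$ be a complete connected minimal surface immersed in $M\times\R$, with compact and possibly empty boundary. The following are equivalent:
\begin{itemize}
\item[(1)] $\Sigma$ has finite total curvature;
\item[(2)] $\Sigma$ is properly immersed, has finite genus and has finite limit set.
\end{itemize}
If these hold and $\partial\Sigma=\emptyset$, then
\begin{equation}\label{e:jm}
\int_\Sigma K\,dA=2\pi\big(\chi(\Sigma)-\Theta(\Sigma)\big).
\end{equation}
\end{thm}

\begin{proof}
Passing to a double cover, we may assume that $\Sigma$ is oriented. We may also assume that it is not compact. If $A$ is the second fundamental form, the Gauss equation gives
\begin{equation}\label{e:gauss}
K\le-\nu^2-\tfrac12|A|^2 .
\end{equation}

Assume (2). By Theorem \ref{t:area}, $\Sigma$ has finitely many ends, so it has finite topology. By the same theorem its intrinsic balls have quadratic area growth, since they lie in extrinsic balls of the same radius. Cap off the boundary with disks and extend the metric. Then Theorem \ref{t:sh} shows that the total curvature is finite.

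Assume (1). In $\HH^2\times\R$, condition (2) and formula \eqref{e:jm} follow from \cite{hr} and \cite{hnst}. See also \cite{po} for the total curvature when $M$ is a surface. We adapt those arguments to our setting.

By \eqref{e:gauss}, $|A|$ and $\nu$ are square integrable. It follows that $|A|\to0$ at infinity (compare \cite{bs}). Indeed, otherwise point selection and rescaling would give divergent, pairwise disjoint intrinsic balls, of a fixed radius after rescaling, on which $|A|\le2$, with $|A|=1$ at the center. The rescaled ambient metrics have bounded curvature, so they are uniformly $C^{1,\alpha}$ in harmonic coordinates \cite{jk}. By Schauder estimates $A$ is uniformly H\"older continuous near the centers. So each ball contributes a definite amount to the scale invariant integral $\int|A|^2$, which is impossible. Since $|\nabla\nu^2|\le2|A|$, we also have $\nu\to0$ at infinity.

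A level curve of $t$, regarded as a curve in $M$, has curvature at most $|A|/|\nabla t|$. Outside a compact part of $\Sigma$ this is at most $\frac12$. Let $\alpha$ be a unit speed curve in $M$ of curvature at most $\frac12$. Let $f$ satisfy $|Df|=1$ and $\Hess f\ge g-df^2$. Then $p=(f\circ\alpha)'$ satisfies
\begin{equation}\label{e:ode}
p'\ge(1-p^2)-\tfrac12\sqrt{1-p^2},
\end{equation}
so $p'>0$ whenever $|p|<\sqrt3/2$. Taking for $f$ the distance from any point of $\alpha$, we find that $p\ge\sqrt3/2$ beyond that point. Thus $\alpha$ is a quasigeodesic. It is not closed, and if it is a ray it converges to a point of $\partial_\infty M$.

By Huber's theorem \cite{hu}, $\Sigma$ has finite topology and each end is conformally a punctured disk. Consider the holomorphic form $\eta=dt+i*dt$. The flat metric $|\eta|^2$ is $|\nabla t|^2$ times the induced metric. So near each puncture it is nonsingular and complete. By Osserman's lemma \cite[Lemma 9.6]{o}, $\eta$ has a pole there. The pole is not simple, since a simple pole would produce closed level curves near the puncture. Let its order be $m+2$, with $m\ge0$. In a suitable coordinate $\omega$, in which the puncture is at $\omega=\infty$, we have $\eta=(\omega^m+\lambda/\omega)\,d\omega$ with $\lambda$ real.

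Hence, outside a compact set, the part $|t|\le T$ of the end consists of $2(m+1)$ half-strips. In the flat metric each is isometric to $[-T,T]\times[0,\infty)$, with $t$ as the first coordinate. Its level curves are quasigeodesic rays at bounded distance from each other. So its projection to $M$ converges to a single ideal point, which does not depend on $T$. This shows that $\Sigma$ is proper and that $\Lambda(\Sigma)$ is finite. Thus (2) holds.

Consider a half-strip converging to $\xi_j$. By Lemma \ref{l:conf}, $b_j\to+\infty$ along its level curves. Apply \eqref{e:ode} to $f=-b_j$. If $p>-\sqrt3/2$ at some point, then eventually $p\ge\frac12$ and $b_j\to-\infty$, a contradiction. So $b_j$ is strictly increasing on these curves. It follows that the half-strip contains exactly one preimage of $(s,\tau)$ under $(b_j,t)$, for $|\tau|\le T$ and $s$ large. By Lemma \ref{l:mult}(3), $\theta_j$ is the number of half-strips converging to $\xi_j$. Therefore $\Theta=\sum(m+1)$, where the sum is over the ends.

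The induced metric is asymptotic to $|\eta|^2$. So each end contributes $\pi(m+1)r^2+o(r^2)$ to the area of an intrinsic ball of radius $r$. Formula \eqref{e:jm} now follows from Theorem \ref{t:sh}.
\end{proof}

We return to $\HH^2\times\R$. The limit set of a surface lying over an ideal polygon is contained in the set of vertices. So we have the following.

\begin{cor}\label{c:poly}
Let $P\subset\HH^2$ be a closed ideal polygon, and let $\Sigma\subset P\times\R$ be a connected, properly immersed minimal surface with compact boundary. Then $\Sigma$ has quadratic area growth and finitely many ends. It has finite total curvature if and only if it has finite genus.
\end{cor}

We also obtain a characterization of the annuli of \cite{p} and \cite{mr} which assumes neither finite total curvature nor convergence of the ends.

\begin{cor}
Let $\Sigma\subset\HH^2\times\R$ be a connected, properly embedded minimal surface without boundary, of finite genus and with two ends. If each end has at most two limit points, then $\Sigma$ is a horizontal catenoid.
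\end{cor}

\begin{proof}
By Theorem \ref{t:ftc} the total curvature is finite, and by \eqref{e:jm} it is not zero. By Lemma \ref{l:conf}, each end lies at bounded distance from a vertical plane $\Pi$. Take a divergent sequence of points of the end, and move it into a compact set by isometries preserving $\Pi$. Since $|A|$ and $\nu$ tend to zero, a subsequence of the moved surfaces converges to a vertical plane. This plane is at bounded distance from $\Pi$, so it is $\Pi$.

Hence, outside a compact set, the nearest point projection of the end to $\Pi$ is a finite covering of the exterior of a disk. The end is embedded, so the sheets are ordered by their signed distance to $\Pi$. Since the covering is connected, it has one sheet. Thus each end is a graph asymptotic to a vertical plane, and Theorem \ref{t:schoen} applies.
\end{proof}

\begin{rem}\
\begin{itemize}
\item[(1)] Neither finiteness condition in Theorem \ref{t:ftc} can be dropped. The saddle towers of \cite{mr} have finite limit set and infinite genus. The slice $\HH^2\times\{0\}$ and the rotational catenoid have genus zero and infinite limit set. All of them are proper and have infinite total curvature.
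\item[(2)] The $k$-noids of \cite{p} have $\Theta=k$ and $\chi=2-k$. So \eqref{e:jm} gives their total curvature $-4(k-1)\pi$, and the bound on the number of ends in Theorem \ref{t:area} is sharp.
\item[(3)] By Corollary \ref{c:bal}, the least density of a nonplanar surface in $\HH^2\times\R$ is $\Theta=2$. It is attained by the Scherk graph over the ideal square, the horizontal catenoids and the saddle towers with four limit points. We do not know whether these are the only connected examples. The corresponding problem in $\R^3$ was recently solved by Bi \cite{bi}.
\end{itemize}
\end{rem}

\end{document}
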